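\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\newtheorem*{standing}{Standing Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\bd}{\partial}
\newcommand{\bdT}{\partial_T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diam}{diam}

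\title[Rank Rigidity Without Geodesic Completeness]{Rank Rigidity Without Geodesic Completeness for CAT(0) Spaces with One-Dimensional Tits Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a proper $\CAT(0)$ space with cocompact isometry group whose Tits boundary is a thick irreducible spherical building of dimension one.
We prove that $X$ is equivariantly isometric, up to a bounded additive error, to a symmetric space or Euclidean building of rank two.
Geodesic completeness is not assumed.
This settles the rank two case left open by Cavallucci, Lytchak, and Stadler.
Together with their results, it shows that an unbounded proper $\CAT(0)$ space with a geometric action and no rank one axis either has an invariant convex subset that is a product of unbounded spaces, or agrees up to bounded additive error with a higher rank symmetric space or Euclidean building.
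\end{abstract}

\maketitle

\section{Introduction}

By work of Ballmann \cite{ballmann} and Burns and Spatzier \cite{bs}, the universal cover of a closed nonpositively curved manifold with no rank one axis is a product or a higher rank symmetric space.
The Rank Rigidity Conjecture (see \cite{bb}) asks for the same conclusion, with Euclidean buildings added to the list, whenever a group $\G$ acts geometrically on a proper, geodesically complete $\CAT(0)$ space $X$.

Ricks \cite{ricks} studied the case $\dim(\bdT X)=1$.
Assuming that $\diam(\bdT X)=\pi$ and that the boundary action is not minimal, he showed that $\bdT X$ is a spherical building or join.
Stadler \cite{stadler} then proved the conjecture for one-dimensional boundaries, and Cavallucci, Lytchak, and Stadler \cite{cls1} have recently proved it in general.
The passage from a building at infinity back to $X$ is made by a theorem of Leeb \cite{leeb}, which requires geodesic completeness.

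The definition of a $\CAT(0)$ group does not include geodesic completeness, so one would like to do without it.
In a second paper \cite{cls2}, Cavallucci, Lytchak, and Stadler extend the alternative at infinity to all proper $\CAT(0)$ spaces with a geometric action.
When $\bdT X$ is an irreducible building of dimension at least two, they deduce that $\G$ acts geometrically on a symmetric space or Euclidean building.
This step rests on Tits's theorem that such buildings are Moufang, which fails in dimension one.
They remark that the conclusion appears to hold in dimension one as well, but leave that case untreated because it requires very different tools.

We prove that case, with a conclusion about the metric of $X$ as well as the group.
Call $f\colon X\to\Delta$ a \emph{rough isometry} if, for some constant $C$, its image is $C$-dense and $|d(fx,fy)-d(x,y)|\le C$ for all $x,y\in X$.
By a \emph{model space} we mean a symmetric space of noncompact type or a proper Euclidean building, of rank at least two, whose boundary is thick and irreducible.

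\begin{maintheorem}[Theorem \ref{main}]\label{A}
Let $X$ be a proper $\CAT(0)$ space with cocompact isometry group, and suppose $\bdT X$ is a thick irreducible spherical building of dimension one.
Then $\Isom(X)$ acts by isometries on a model space $\Delta$ of rank two, and there is an equivariant rough isometry $X\to\Delta$.
\end{maintheorem}

No discrete group is needed here.
If $\G$ does act geometrically on $X$, then it acts geometrically on $\Delta$, with the same translation lengths.
We obtain a version of Ricks's rigidity result for spaces that need not be geodesically complete.

\begin{maincorollary}[Corollary \ref{ricks improved}]\label{B}
Let $\G$ act geometrically on a proper $\CAT(0)$ space $X$ with $\dim(\bdT X)=1$.
If $\diam(\bdT X)=\pi$ and the action on $\bd X$ is not minimal, then one of the following holds:
\begin{enumerate}
\item[(a)] some closed convex $\G$-invariant subset of $X$ is a product of two unbounded spaces;
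\item[(b)] $\G$ acts geometrically on a model space $\Delta$, and there is a $\G$-equivariant rough isometry $X\to\Delta$.
\end{enumerate}
\end{maincorollary}

Theorem \ref{A} and Corollary \ref{B} do not depend on the preprints \cite{stadler,cls1,cls2}.
Using the results of \cite{cls2}, quoted as Theorem \ref{cls} below, we reach a statement with no restriction on dimension.

\begin{maintheorem}[Theorem \ref{all ranks}]\label{C}
Let $\G$ act geometrically on an unbounded proper $\CAT(0)$ space $X$.
If $\G$ has no rank one axis, then \textnormal{(a)} or \textnormal{(b)} holds.
\end{maintheorem}

Compared with \cite[Corollary 2]{cls2}, what is new is the model in rank two and the rough isometry in every rank.
We do not prove that $X$ contains a convex copy of $\Delta$, and we do not know whether it must.
For real hyperbolic spaces the analogous assertion is false, by examples of Monod and Py \cite{mp}.

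The proof of Theorem \ref{A} starts from Leeb's holonomy construction \cite{leeb}.
Combined with a theorem of Caprace, Cornulier, Monod, and Tessera \cite{ccmt}, it attaches a tree or a rank one symmetric space to each vertex at infinity.
In the case of trees we construct $\Delta$ as a space of functions on the vertices, in the spirit of spaces of norms \cite{gi,parreau} and of polygons with valuation \cite{svm}.
In the other case we show that the boundary is Moufang.
For this we let the rank one unipotent groups act on a space of frames, and prove that their commutation relations are constant along orbits.
This strategy is inspired by the work of Spatzier and Vinhage on Cartan actions \cite{sv}.
Our argument combines the classical Mautner phenomenon with an identity from the theory of Moufang polygons \cite[Chapter 6]{tw}.

\section{The Spaces}

\subsection{CAT(0) spaces}

See \cite{bh} for background.
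Let $X$ be a proper $\CAT(0)$ space with basepoint $o$.
For $p\in\bd X$, let $b_p$ be the Busemann function with $b_p(o)=0$ that decreases along rays to $p$.
It is convex, it is jointly continuous in $p$ and its argument, and its asymptotic slope along a ray to $q$ is $-\cos\angle(p,q)$.
Every isometry $\gamma$ satisfies
\begin{equation}\label{cocycle}
b_{\gamma p}(\gamma x)=b_p(x)+b_{\gamma p}(\gamma o).
\end{equation}

\begin{convention}
Limits in $\bd X$ are taken in the cone topology, and distances are Tits angles.
The angle is lower semicontinuous for this topology.
\end{convention}

\subsection{Spherical buildings}

We say that $\bd X$ \emph{is a building} if $\bdT X$ is a thick irreducible spherical building of dimension $r-1\ge1$; see \cite{kl}.
Then chambers have diameter less than $\pi/2$, and every point has an antipode in every apartment.
Each apartment bounds an $r$-flat \cite[Proposition 2.1]{leeb}, which is unique up to parallelism.
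The word \emph{flat} will refer to these $r$-flats.
Apartments are said to \emph{converge} to an apartment if their vertices, labelled by the Coxeter complex, do.

\begin{lemma}\label{bounded flats}
Suppose $\bd X$ is a building.
If the apartments $\bd F_k$ converge to an apartment $a$, then the flats $F_k$ all meet one bounded set.
\end{lemma}

\begin{proof}
Otherwise we may assume that the projections $z_k$ of $o$ to $F_k$ converge to some $q\in\bd X$.
For $p\in\bd F_k$ we have $b_p(z_k)\le b_p(o)=0$, so $b_p\le0$ on $[o,z_k]$.
In the limit, $\angle(q,\xi)\le\pi/2$ for every vertex $\xi$ of $a$.
But some vertex of $a$ is at distance less than $\pi/2$ from an antipode of $q$.
\end{proof}

Call $\bd X$ a \emph{compact building} if, in addition, the chambers form a compact set under pointwise convergence of their type-preserving parametrizations.
In a compact building opposition is an open relation.
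Moreover, projections between opposite panels, and the apartment spanned by two opposite chambers, depend continuously on the data.
(Use compactness and the uniqueness of minimal galleries of a given type; see \cite{gkmw}.)

A building of dimension one is a \emph{generalized $n$-gon} with $n\ge3$.
This is a bipartite graph of diameter $n$ and girth $2n$, with all valences at least three, whose edges have Tits length $\pi/n$.
We write $V$ for its vertex set and $\Lk(\xi)$ for the set of neighbors of $\xi\in V$.
\emph{Paths} do not backtrack, and their \emph{length} is their number of edges.
Every path of length $n+1$ lies in a unique apartment.

The paths of length $n$ joining opposite vertices $\xi,\zeta$ are called \emph{meridians}.
They define a bijection $\Lk(\xi)\to\Lk(\zeta)$, called a \emph{perspectivity}.
Two vertices of the same type have a common opposite, and the compositions of perspectivities that begin and end at $\xi$ act $2$-transitively on $\Lk(\xi)$ \cite[Chapter 1]{vm}.

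A \emph{root} is a path of length $n$.
The polygon is \emph{Moufang} if, for each root, the automorphisms fixing all neighbors of its interior vertices act transitively on the apartments containing it.

\subsection{Model spaces}

\begin{theorem}\label{classification}
\begin{enumerate}
\item \textnormal{(\cite[Theorem 1.2 and Propositions 6.3--6.4]{gkmw})}
An infinite compact irreducible Moufang building of rank at least two is isomorphic, by a homeomorphism, to the boundary of a symmetric space of noncompact type or of a locally finite Bruhat--Tits building.
\item \textnormal{(\cite[Addendum 1.3]{leeb})}
Every homeomorphism of the boundary of an irreducible higher rank symmetric space that preserves the Tits metric is induced by a unique isometry.
\end{enumerate}
\end{theorem}

We will recognize Euclidean buildings as follows.
Fix a finite reflection group $W$ of $\R^r$, and put $\widetilde W=\R^r\rtimes W$.

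\begin{theorem}[{\cite[Theorem 1.21]{parreau}}; see also \cite{bss}]\label{axioms}
Let $\Delta$ be a set with a $\widetilde W$-invariant family of injective charts $\R^r\to\Delta$, whose images are called apartments.
Suppose the following.
\begin{enumerate}
\item Two apartments meet in a closed convex set, on which their charts differ by an element of $\widetilde W$.
\item Any two points lie in an apartment.
\item Any two sectors have subsectors that lie in a common apartment.
\item The distance defined by the charts satisfies the triangle inequality.
\end{enumerate}
Then $\Delta$ is a Euclidean building.
\end{theorem}

\section{The Group Action}

\begin{standing}
From here on, $X$ is an unbounded proper $\CAT(0)$ space, and $\G$ is a group acting cocompactly on $X$ by isometries.
\end{standing}

\subsection{Known results}

\begin{theorem}\label{cocompact facts}
\begin{enumerate}
\item \textnormal{(\cite[Corollary 3]{go})}
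There is $D_0$ such that for all $x,y\in X$, some ray from $x$ passes within $D_0$ of $y$.
\item \textnormal{(\cite[Theorem C]{kleiner})}
Every asymptotic cone of $X$ has geometric dimension at most $1+\dim(\bdT X)$.
\item \textnormal{(\cite[Proposition 2.13]{cm})}
If $\bdT X$ is a nontrivial join, then a minimal nonempty closed convex $\G$-invariant subset of $X$ is a product of two unbounded spaces.
\end{enumerate}
\end{theorem}

The minimal subsets in (3) exist, and have full boundary, by cocompactness.
Letting $x$ tend to $p\in\bd X$ in (1), we see that some line ending at $p$ passes within $D_0$ of $o$.

\begin{theorem}[{\cite[Theorems D and 8.1]{ccmt}}]\label{ccmt}
Let $H$ be a non-elementary hyperbolic locally compact group that acts transitively on its boundary.
Then $H$ acts continuously, properly, cocompactly, and by isometries on a rank one symmetric space of noncompact type or on a locally finite tree without leaves.
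\end{theorem}

The next result is used only for Theorem \ref{C}.
Its source is a recent preprint, whose authors describe their argument as a proposed proof.

\begin{theorem}[{\cite[Theorem 1, and Corollary 2 with its proof]{cls2}}]\label{cls}
Suppose $\G$ acts geometrically and has no rank one axis.
Then $\bdT X$ is a nontrivial join or a building.
If it is a building of dimension at least two, then it is compact, $\G$ acts geometrically on a model space $\Delta$, and there is an equivariant homeomorphism $\bd X\to\bd\Delta$ preserving the Tits metric.
\end{theorem}

\subsection{Nearby flats}

Say that apartments $a_1,a_2$ \emph{branch} from an apartment $a$ along a wall $w$ if $a\cap a_1$ and $a\cap a_2$ are the two halves of $a$ bounded by $w$, and $a_1\cap a_2$ is a third half-apartment bounded by $w$.

\begin{lemma}\label{nearby}
Suppose $\bd X$ is a compact building.
There is a constant $D$ with the following properties.
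\begin{enumerate}
\item Any two points of $X$ lie within $D$ of a common flat.
\item For every flat $F$, point $x\in F$, and wall $w\subset\bd F$, there are flats $F_1,F_2$ within $D$ of $x$ whose boundaries branch from $\bd F$ along $w$.
\end{enumerate}
Furthermore, every panel lies in infinitely many chambers.
\end{lemma}

\begin{proof}
First, there is $D_1$ such that for each point $x$ and chamber $\sigma$, some flat asymptotic to $\sigma$ passes within $D_1$ of $x$.
Indeed, given a sequence $(x_k,\sigma_k)$, we may translate by $\G$ and pass to a subsequence so that $x_k$ is bounded and $\sigma_k\to\sigma$.
The apartments spanned by $\sigma_k$ and a fixed chamber opposite $\sigma$ converge, so Lemma \ref{bounded flats} applies.
For (1), choose $\sigma$ to contain the endpoint of a ray from $x$ that passes within $D_0$ of $y$.
This ray stays within $D_1$ of the flat.

For (2), it likewise suffices to consider a convergent sequence $(F_k,x_k,w_k)\to(F,x,w)$.
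Choose opposite panels $\tau_k,\tau_k'\subset w_k$ converging to $\tau,\tau'$, and a chamber at $\tau'$ outside $\bd F$.
Its projections $\sigma_k$ to $\tau_k$ converge to a chamber outside $\bd F$.
For large $k$, the chamber $\sigma_k$ spans an apartment with each of the two chambers of $\bd F_k$ at $\tau_k'$.
These two apartments branch from $\bd F_k$ along $w_k$.
They converge, so Lemma \ref{bounded flats} applies again.

Finally, fix $F$ and $w$.
By Lemma \ref{bounded flats}, the flats with a given boundary lie at uniformly bounded distance from each other.
Hence a single half-apartment can serve in (2) only for points $x$ in a strip of finite width parallel to $w$.
Finitely many strips do not cover $F$.
\end{proof}

\subsection{Rough isometries}

The following proposition reduces our task to finding a model space with the right boundary.
It uses a principle familiar from quasi-isometric rigidity (cf.\ \cite{kl}): preserving an irreducible family of wall directions forces a map to be a homothety.

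\begin{proposition}\label{rough}
Suppose $\bd X$ is a compact building.
Let $\G$ act by isometries on a model space $\Delta$ with basepoint $o'$, and suppose that
\begin{enumerate}
\item there is an equivariant homeomorphism $\bd X\to\bd\Delta$ preserving the Tits metric;
\item the set $\{\gamma o' : d(o,\gamma o)\le R\}$ is bounded for every $R$.
\end{enumerate}
Then, after rescaling $\Delta$, there is an equivariant rough isometry $X\to\Delta$.
\end{proposition}

\begin{proof}
Fix $R$ such that $\G o$ is $R$-dense, and let $f(x)$ be the circumcenter of the set $\{\gamma o' : d(x,\gamma o)\le R\}$.
Then $f$ is equivariant, and it takes sets of a given diameter to uniformly bounded sets.
For a flat $F\subset X$, let $F'\subset\Delta$ be the flat with the same boundary.
A bound on $d(x,F)$ gives a bound on $d(fx,F')$.
To see this, translate a sequence of pairs $(x_k,F_k)$ so that it subconverges, and apply Lemma \ref{bounded flats} in $\Delta$.

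Below, $O(1)$ denotes a quantity bounded independently of all points and flats.
Fix $F$, and let $\phi\colon F\to F'$ be $f$ followed by projection to $F'$.
Thus $d(\phi x,fx)=O(1)$.
Identify both flats with $\R^r$, compatibly with their common boundary, so that $\phi(0)=0$.

Let $\alpha$ be a unit linear form whose kernel is a wall.
Suppose $x,y\in F$ and $\alpha(x)=\alpha(y)$.
Take $F_1,F_2$ from Lemma \ref{nearby}(2).
The distance to $F_i$ is convex and bounded on $x+\ker\alpha$, hence constant there.
So $\phi x$ and $\phi y$ both lie within $O(1)$ of $F_1'$ and of $F_2'$.
Now $F'\cup F_1'\cup F_2'$ is the product of $\ker\alpha$ with an ideal triangle, either in a tree or in one of finitely many rank one symmetric spaces.
The points of one side that are near both other sides form a uniformly bounded set.
Therefore $\alpha(\phi x)-\alpha(\phi y)=O(1)$.
In other words,
\[\alpha\circ\phi=\phi_\alpha\circ\alpha+O(1)\]
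for a locally bounded function $\phi_\alpha\colon\R\to\R$ with $\phi_\alpha(0)=0$.

Let $\alpha,\beta$ be two such forms that are neither proportional nor orthogonal.
Reflecting $\beta$ in $\ker\alpha$ gives a third form $\delta=\lambda\alpha+\beta$ with $\lambda\ne0$.
Then
\[\phi_\delta(\lambda t+t')=\lambda\phi_\alpha(t)+\phi_\beta(t')+O(1)\qquad(t,t'\in\R).\]
Comparing with the cases $t=0$ and $t'=0$ shows that $\phi_\delta$ is additive up to $O(1)$.
Being locally bounded, it is linear up to $O(1)$.
The same then holds for $\phi_\alpha$ and $\phi_\beta$, with the same slope.
By irreducibility, $\phi(x)=\kappa_Fx+O(1)$ for a single real number $\kappa_F$.

Asymptotic rays have images at bounded distance, so $|\kappa_F|$ is the same for flats with a common boundary point.
Hence $\kappa=|\kappa_F|$ does not depend on $F$.

Suppose $\kappa=0$.
By Lemma \ref{nearby}(1), $f$ is bounded, so all flats of $\Delta$ meet one ball.
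Then every sequence of apartments subconverges, so all flats of $X$ meet one ball by Lemma \ref{bounded flats}.
By cocompactness each flat is coarsely dense in $X$, contrary to thickness.

Thus we may rescale $\Delta$ so that $\kappa=1$.
Lemma \ref{nearby}(1) now gives $d(fx,fy)=d(x,y)+O(1)$ for all $x,y\in X$.
The image of $f$ is coarsely dense because the flats $F'$ cover $\Delta$.
\end{proof}

\section{One-Dimensional Boundary}

\begin{standing}
Until Section \ref{conclusion}, assume that $\G=\Isom(X)$ and that $\bdT X$ is a generalized $n$-gon with $n\ge3$.
Put $c=\cos\frac\pi n$ and $s=\sin\frac\pi n$.
\end{standing}

\subsection{Busemann functions of vertices}

\begin{lemma}[cf.\ {\cite[Proposition 3.5]{cm}}]\label{compact}
The building $\bd X$ is compact.
\end{lemma}

\begin{proof}
Let $\sigma_k=[\xi_k,\eta_k]$ be chambers.
Choose a line that ends at $\xi_k$ and contains a point $x_k$ within $D_0$ of $o$.
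Its other endpoint $\zeta_k$ satisfies $\angle(\xi_k,\eta_k)+\angle(\eta_k,\zeta_k)=\pi$.
Hence $\angle_{x_k}(\xi_k,\eta_k)=\pi/n$, and $\sigma_k$ bounds a flat sector with tip $x_k$.
A subsequence of these sectors converges.
Along it, $\sigma_k$ converges to a Tits geodesic $\sigma$ of length $\pi/n$.

Suppose $\sigma$ has a vertex $\theta$ in its interior.
Take $p,q\in\sigma$ on either side of $\theta$, at a small distance $\eps$ from it.
Leaving $\theta$ along a third chamber, travel a distance $\pi-\eps$ to a point $z$.
Then $z$ is antipodal to both $p$ and $q$.
If $p_k,q_k\in\sigma_k$ correspond to $p,q$, then $\angle(z,p_k)+\angle(z,q_k)\le2\pi-2\eps$, because $z$ and $\sigma_k$ lie in a common apartment.
This contradicts lower semicontinuity, so $\sigma$ is a chamber.

Finally, if $\xi_k\to\xi$, then by semicontinuity any vertex opposite $\xi$ is opposite $\xi_k$ for large $k$.
So types are preserved in the limit.
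\end{proof}

Consequently the path joining two vertices at graph distance $n-1$ depends continuously on them.
Also, if $\xi_k\to\xi$, then every neighbor of $\xi$ is a limit of neighbors of $\xi_k$: use perspectivities from a fixed vertex opposite $\xi$.
It follows that convergent paths of length at most $n$, and convergent pairs of opposite vertices, can be extended to convergent apartments.

For $\eta\in\Lk(\xi)$, put
\[h_{\xi\eta}=(b_\eta-c\,b_\xi)/s.\]

\begin{lemma}\label{g}
Let $(\eta,\xi,\eta')$ be a path.
The function $h_{\xi\eta}+h_{\xi\eta'}$ takes a single value $g_\xi(\eta,\eta')$ on the union of all flats asymptotic to this path.
\end{lemma}

\begin{proof}
The function is constant on each such flat, by plane trigonometry.
Let $F,F'$ be two of them, and let $x_k\in F$ and $x_k'\in F'$ be the points at time $k$ on fixed rays to $\xi$.
Choose $\gamma_k\in\G$ with $\gamma_kx_k$ bounded.
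Pass to a subsequence so that the translated flats and paths converge.

Sectors in $F$ and $F'$ over the arc $[\eta,\eta']$ are at finite Hausdorff distance, and they contain larger and larger disks about $x_k$ and $x_k'$.
So the limit flats are parallel.
By \eqref{cocycle}, the difference of the two values is unchanged by $\gamma_k$.
It vanishes in the limit, because the Busemann functions concerned are constant on the common perpendiculars of the parallel flats.
\end{proof}

For vertices $\xi,\zeta$, put $m(\xi,\zeta)=\inf_X(b_\xi+b_\zeta)$.
If $\xi,\zeta$ are opposite, the infimum is attained on every line joining them; otherwise it is $-\infty$.
By Lemma \ref{bounded flats} and the remarks above, $g$ is continuous, and $m$ is continuous at opposite pairs.
Since $m$ is also upper semicontinuous, the map $m\colon V\times V\to[-\infty,\infty)$ is continuous.

Let $B$ be a real function on some set of vertices.
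Its \emph{defect} on a path $(\eta,\xi,\eta')$ is
\[B(\eta)+B(\eta')-2cB(\xi)-s\,g_\xi(\eta,\eta').\]
If $\xi_0,\dots,\xi_n$ is a path and $\delta_i$ is the defect on $(\xi_{i-1},\xi_i,\xi_{i+1})$, then
\begin{equation}\label{telescope}
s\bigl(B(\xi_0)+B(\xi_n)-m(\xi_0,\xi_n)\bigr)=\sum_{i=1}^{n-1}\delta_i\sin\frac{i\pi}n.
\end{equation}
Indeed, choose $z$ in a flat asymptotic to the path, and put $e_i=B(\xi_i)-b_{\xi_i}(z)$.
Then $\delta_i=e_{i-1}+e_{i+1}-2ce_i$, and the sum telescopes to $s(e_0+e_n)$.

For an apartment $a$, let $E_a$ be the set of functions on its vertices whose defects all vanish.
Such a function is determined by its values on one chamber.
So for any flat $F$ bounded by $a$, the map $z\mapsto(b_\xi(z))_{\xi\in a}$ is a bijection $F\to E_a$.
This makes $E_a$ a Euclidean plane with boundary $a$, independently of the choice of $F$.

\subsection{The rank one spaces}

\begin{proposition}\label{rank one}
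For each vertex $\xi$ there is a space $Z_\xi$, which is a rank one symmetric space or a locally finite tree without leaves, together with a homeomorphism $\bd Z_\xi\cong\Lk(\xi)$, such that the following hold.
\begin{enumerate}
\item Perspectivities, and the maps $\Lk(\xi)\to\Lk(\gamma\xi)$ given by $\gamma\in\G$, extend uniquely to isometries between these spaces.
\item There are Busemann functions $\beta_{\xi\eta}$ on $Z_\xi$, centered at the points $\eta\in\Lk(\xi)$, with $\min(\beta_{\xi\eta}+\beta_{\xi\eta'})=g_\xi(\eta,\eta')$ for all $\eta\ne\eta'$.
\item Either all $Z_\xi$ are trees or all are symmetric spaces.
\end{enumerate}
\end{proposition}

\begin{proof}
We first recall Leeb's holonomy \cite{leeb}.
For $\zeta$ opposite $\xi$, the union of the lines from $\zeta$ to $\xi$ splits as $P(\xi,\zeta)=\R\times C$.
The boundary of $C$ is Tits-discrete.
It is the set of meridians, which we identify with both $\Lk(\xi)$ and $\Lk(\zeta)$.
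On $P(\xi,\zeta)$, the function $h_{\xi\eta}$ is a Busemann function of the factor $C$.
By \cite[Proposition 2.2]{leeb}, there is a minimal closed convex subset $Y(\xi,\zeta)\subseteq C$ with full boundary.

Let $Y=Y(\xi,\zeta)$ and $Y'=Y(\xi,\zeta')$ be two such sets.
Let $\Phi_k\colon X\to X$ move each point a distance $k$ toward $\xi$.
For suitable $\gamma_k\in\G$, a subsequence of $\gamma_k\Phi_k$ converges to a $1$-Lipschitz map.
This map embeds both $P(\xi,\zeta)$ and $P(\xi,\zeta')$ isometrically, and it sends all their lines ending at $\xi$ to parallel lines.
So $Y$ and $Y'$ embed in a single cross section, with their boundaries matched by the identity of $\Lk(\xi)$.
The distance to one image is convex on the other, and its nonempty sublevel sets have full boundary.
By minimality it is constant, and projection gives an isometry $Y\to Y'$ inducing the identity on $\Lk(\xi)$.

Write $Y_\xi$ for any one of these spaces.
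Since $P(\xi,\zeta)=P(\zeta,\xi)$, all the maps in (1) extend to isometries between the spaces $Y_\xi$.
In particular, $H=\Isom(Y_\xi)$ is $2$-transitive on $\bd Y_\xi$.

As $\R\times Y_\xi$ embeds in $X$, Theorem \ref{cocompact facts}(2) shows that all asymptotic cones of $Y_\xi$ are $\R$-trees.
So $Y_\xi$ is Gromov hyperbolic.
Its boundary is infinite by Lemma \ref{nearby}, so the space of pairs of distinct boundary points is noncompact, and hence so is $H$.
Having no finite orbit at infinity, $H$ contains a loxodromic element.
By $2$-transitivity, $H$ is therefore cocompact on the union of all lines of $Y_\xi$, which is quasiconvex.
Theorem \ref{ccmt} now gives an $H$-space $Z_\xi$ equivariantly quasi-isometric to this union.
Use the same model for isometric spaces $Y_\xi$.
Then (1) holds.

For (2), fix $\eta\in\Lk(\xi)$.
Its stabilizer in $H$ has two Busemann characters, one from $Y_\xi$ and one from $Z_\xi$.
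They have the same sign on every element, since the sign records whether the element is loxodromic and, if so, whether $\eta$ is attracting or repelling.
So they are positively proportional, and we scale $Z_\xi$ to make them equal.

By transitivity, there is then an $H$-equivariant bijection $b\mapsto\hat b$ from the Busemann functions of $Y_\xi$ to those of $Z_\xi$ that preserves centers and commutes with adding constants.
For distinct centers, $\min(b+b')-\min(\hat b+\hat b')$ depends only on the centers and is $H$-invariant.
Hence it is constant, and we shift the bijection to make it zero.
Take $\beta_{\xi\eta}$ to be the image of $h_{\xi\eta}|_{Y_\xi}$.

For (3), suppose $\Lk(\xi)$ is a sphere, and let $\eta_0\ne\eta_1$ be points of it.
For $i=0,1$, let $\theta_i$ be the end of a path of length $n-1$ that starts with $\xi,\eta_i$.
Let $\zeta\ne\zeta'$ be neighbors of $\theta_1$ opposite $\xi$.
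Each $\eta\in\Lk(\xi)\setminus\{\eta_0\}$ is opposite $\theta_0$.
Take the neighbor of $\eta$ closest to $\zeta$, and let $\psi(\eta)\in\Lk(\theta_0)$ be its image under the perspectivity.
Define $\psi'$ in the same way using $\zeta'$.
These continuous maps agree at $\eta_1$ and nowhere else, so they are not both constant.
Their domain is connected, so $\Lk(\theta_0)\cong\Lk(\eta_1)$ is not totally disconnected.
Thus both types of vertices carry symmetric spaces.
\end{proof}

Since there are at least three neighbors, the equations in (2) determine the additive constants in the functions $\beta_{\xi\eta}$.
They also show that $\beta_{\xi\eta}$ is continuous in $\eta$.

\begin{lemma}\label{opposite}
Let $\xi,\zeta$ be opposite, and identify $Z_\xi$ with $Z_\zeta$ by the perspectivity.
Let $\eta\in\Lk(\xi)$ and $\theta\in\Lk(\zeta)$ lie on different meridians.
Then
\[s\bigl(\beta_{\xi\eta}(y)+\beta_{\zeta\theta}(y)\bigr)\ge m(\eta,\theta)-c\,m(\xi,\zeta),\]
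with equality exactly when $y$ lies on the line from $\eta$ to $\theta$.
\end{lemma}

\begin{proof}
Let $\theta'\in\Lk(\xi)$ lie on the meridian of $\theta$.
The difference $h_{\zeta\theta}-h_{\xi\theta'}$ is a constant $k(\theta)$ on $P(\xi,\zeta)$.
The functions $\beta_{\xi\theta'}+k(\theta)$ satisfy the equations of Proposition \ref{rank one}(2) at $\zeta$, so they are the functions $\beta_{\zeta\theta}$.
Hence $\min(\beta_{\xi\eta}+\beta_{\zeta\theta})$ is the value of $h_{\xi\eta}+h_{\zeta\theta}$ on a flat bounded by the two meridians.
That value is $(m(\eta,\theta)-c\,m(\xi,\zeta))/s$.
\end{proof}

Let $x\in E_a$, and let $\xi$ be a vertex of $a$ with neighbors $\eta^\pm$ in $a$.
Since the defect vanishes, there is a unique point $\pr_\xi x$ on the line from $\eta^-$ to $\eta^+$ in $Z_\xi$ such that
\[x(\eta^\pm)=c\,x(\xi)+s\,\beta_{\xi\eta^\pm}(\pr_\xi x).\]
By Lemma \ref{opposite}, if $\zeta\in a$ is opposite $\xi$ then the perspectivity takes $\pr_\xi x$ to $\pr_\zeta x$.

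\subsection{The case of trees}

In this subsection all $Z_\xi$ are trees.

\begin{definition}
Let $\Delta$ be the set of functions $B\colon V\to\R$ such that for every $\xi\in V$ there is a point $y_\xi(B)\in Z_\xi$ with
\[B(\eta)=cB(\xi)+s\,\beta_{\xi\eta}(y_\xi(B))\qquad\text{for all }\eta\in\Lk(\xi).\]
\end{definition}

For $B\in\Delta$, the defect on $(\eta,\xi,\eta')$ is nonnegative, and it vanishes exactly when $y_\xi(B)$ lies on the line from $\eta$ to $\eta'$.
As the trees have no leaves, a path with zero defects can always be prolonged with zero defects.

If a function $B$ has nonnegative defects, then \eqref{telescope} gives
\begin{equation}\label{duality}
B(\xi)+B(\zeta)\ge m(\xi,\zeta).
\end{equation}
Call $(\xi,\zeta)$ \emph{tight} for $B$ if equality holds.
This happens if and only if $\xi,\zeta$ are opposite and the defects vanish along one meridian, or equivalently along all of them.

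\begin{lemma}\label{extension}
Every $x\in E_a$ has a unique extension $B_x\in\Delta$, namely
\[B_x(\theta)=\max_{\xi\in a\cap V}\bigl(m(\theta,\xi)-x(\xi)\bigr).\]
Moreover, for each chamber $[\theta,\eta]$ there is a chamber $[\xi,\xi']\subset a$ such that $(\theta,\xi)$ and $(\eta,\xi')$ are tight for $B_x$.
\end{lemma}

\begin{proof}
Let $B$ be given by the formula.
It is finite and extends $x$.
Fix $\theta$, and choose $\xi\in a$ attaining the maximum.
Identify $Z_\theta$ with $Z_\xi$, and put $y=\pr_\xi x$.

Let $\eta\in\Lk(\theta)$.
If $\xi'$ is a neighbor of $\xi$ in $a$ that is opposite $\eta$, then Lemma \ref{opposite} gives
\begin{equation}\label{upper}
m(\eta,\xi')-x(\xi')\le cB(\theta)+s\,\beta_{\theta\eta}(y).
\end{equation}
Now $y$ lies on the line joining the two neighbors of $\xi$ in $a$.
Because $Z_\xi$ is a tree, $y$ also lies on the line from $\eta$ to one of them.
Choose $\xi'$ to be that neighbor.
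Then equality holds in \eqref{upper}, so
\begin{equation}\label{lower}
B(\eta)\ge m(\eta,\xi')-x(\xi')=cB(\theta)+s\,\beta_{\theta\eta}(y).
\end{equation}
Since $\theta$ and $\eta$ were arbitrary, all defects of $B$ are nonnegative.

If $\theta\in a$, then every vertex of $a$ opposite $\eta$ is a neighbor of $\xi$.
So \eqref{upper} gives equality in \eqref{lower}.
Thus $B$ satisfies the condition defining $\Delta$ at each vertex $\theta\in a$, with the point $\pr_\theta x$.

Return to a general $\theta$, and consider the path $\theta,\eta,\dots,\xi,\xi'$ of length $n+1$.
Since $(\theta,\xi)$ is tight, the defects vanish at its vertices strictly between $\theta$ and $\xi$.
The defect at $\xi$ vanishes too, by the previous paragraph and the choice of $\xi'$.
Therefore $(\eta,\xi')$ is tight, which means that equality holds in \eqref{lower}.
This proves that $B\in\Delta$, and also the last assertion.

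Let $B'\in\Delta$ be another extension.
Then $B'\ge B$ by \eqref{duality}.
By prolonging paths, every vertex belongs to a pair that is tight for $B'$.
Applying \eqref{duality} for $B$ to this pair gives $B'=B$.
\end{proof}

We now regard each $E_a$ as a subset of $\Delta$.
It consists of the functions whose defects vanish on $a$.
If $a$ has consecutive vertices $\xi_0,\dots,\xi_{2n-1}$, it follows that
\begin{equation}\label{membership}
B\in E_a\iff(\xi_0,\xi_n)\text{ and }(\xi_1,\xi_{n+1})\text{ are tight for }B.
\end{equation}
Given $B\in\Delta$, any chamber can be prolonged to a path of length $n+1$ with zero defects.
So $B\in E_a$ for some apartment $a$ containing that chamber.
In particular, every $B\in\Delta$ is continuous on $V$, by Lemma \ref{extension}.

\begin{lemma}\label{is building}
The set $\Delta$ is a Euclidean building with apartments $E_a$.
\end{lemma}

\begin{proof}
As charts we take the isometries $\R^2\to E_a$ that preserve types at infinity.
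For a chamber $\sigma=[\theta,\eta]$, with its vertices ordered by type, put $\rho_\sigma(B)=(B(\theta),B(\eta))$.
Regard these as oblique coordinates on the model plane, so that $\rho_\sigma$ is the inverse of a chart on $E_a$ whenever $\sigma\subset a$.

For arbitrary $a$, Lemma \ref{extension} covers $E_a$ by finitely many closed convex sets, on each of which
\[\rho_\sigma(x)=\bigl(m(\theta,\xi)-x(\xi),\ m(\eta,\xi')-x(\xi')\bigr)\]
for a fixed chamber $[\xi,\xi']\subset a$ opposite $\sigma$.
Up to a translation this is $\rho_{\sigma'}$, where $\sigma'$ is the chamber of $a$ opposite $[\xi,\xi']$.
So on each piece $\rho_\sigma$ agrees with the inverse of a chart.
In particular it is $1$-Lipschitz on $E_a$.
We check the conditions of Theorem \ref{axioms}.

(1) Let $\sigma\subset a'$.
Each function $x\mapsto B_x(\theta)$ is convex on $E_a$.
By \eqref{duality} and \eqref{membership}, the set $E_a\cap E_{a'}$ is closed and convex in $E_a$, and both coordinates of $\rho_\sigma$ are convex and concave on it.
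So $\rho_\sigma$ is affine there.
If the intersection is nonempty, one of the pieces above contains a nonempty relatively open subset of it.
The corresponding inverse chart then agrees with $\rho_\sigma$ on the whole intersection.

(2) Let $B,B'\in\Delta$, and let $\xi$ maximize $|B-B'|$ on the compact set $V$.
We may assume $B(\xi)\ge B'(\xi)$.
Choose $\zeta$ so that $(\xi,\zeta)$ is tight for $B$.
Maximality gives $B'(\xi)+B'(\zeta)\le B(\xi)+B(\zeta)$, so the pair is tight for $B'$ as well.
Choose a line in $Z_\xi$ through $y_\xi(B)$ and $y_\xi(B')$.
Its ends determine two meridians from $\xi$ to $\zeta$, which form an apartment $a$.
By \eqref{membership}, both $B$ and $B'$ lie in $E_a$.

(3) Any two chambers lie in an apartment.
So it suffices to show that if $\sigma\subset a\cap a'$, then $E_{a'}$ contains a sector of $E_a$ asymptotic to $\sigma$.
Let $\theta$ be a vertex of the chamber of $a'$ opposite $\sigma$.
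All vertices opposite $\theta$ have the same type.
For $x$ in a sufficiently deep sector asymptotic to $\sigma$, the maximum defining $B_x(\theta)$ is therefore attained at the vertex of $\sigma$ of this type.
Now apply \eqref{membership}.

(4) Given $B,B',B''$, choose $a$ with $B,B''\in E_a$ and a chamber $\sigma\subset a$.
The map $\rho_\sigma$ preserves $d(B,B'')$ and does not increase the other two distances.
\end{proof}

\begin{proposition}\label{tree case}
If all $Z_\xi$ are trees, then $\Delta$ is a model space satisfying the hypotheses of Proposition \ref{rough}.
\end{proposition}

\begin{proof}
The maps $\rho_\sigma$ show that the metric of $\Delta$ is bi-Lipschitz equivalent to the supremum distance between functions.
Fix $B_0\in\Delta$, and let $\mathcal A$ be the set of labelled apartments $a$ with $B_0\in E_a$.
Tightness for $B_0$ is a closed condition, and tight pairs are opposite.
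Hence $\mathcal A$ is compact.

Consider the map $\mathcal A\times\R^2\to\Delta$ that sends $(a,t)$ to the point $B_0+t$ of $E_a$.
It is onto, and it is continuous by the formula in Lemma \ref{extension}.
Since $d(B_0,B_0+t)=|t|$, we conclude that $\Delta$ is proper and that every ray from $B_0$ lies in some $E_a$.

By step (3) above, the identifications $a=\bd E_a$ therefore combine to an isomorphism of spherical buildings $\bd X\to\bd\Delta$.
If $p_k\to p$ in $\bd X$, we may place the points $p_k$ in apartments $a_k\in\mathcal A$ and pass to convergent subsequences.
This shows that the isomorphism is continuous, and hence a homeomorphism.

Finally, let $\G$ act on functions by $(\gamma B)(\gamma\xi)=B(\xi)+b_{\gamma\xi}(\gamma o)$.
By \eqref{cocycle}, $\gamma$ maps $E_a$ isometrically to $E_{\gamma a}$ and respects the formula in Lemma \ref{extension}.
So $\G$ acts on $\Delta$ by isometries, with the given action at infinity.
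Also $\sup|\gamma B_0-B_0|\le2\sup|B_0|+d(o,\gamma o)$.
\end{proof}

\subsection{The case of symmetric spaces}

In this subsection all $Z_\xi$ are symmetric spaces.
We will prove that $\bd X$ is Moufang.

Label the vertices of apartments consecutively as $\xi_i$, $i\in\Z/2n$, with the type of $\xi_i$ determined by the parity of $i$.
For each $i$, fix a copy $Z_i=Z_{i+n}$ of the space attached to vertices of that type.
Fix a line in it, called the \emph{axis}, with endpoints $\eps_i$ and $\eps_{i+n}$, and a point $o_i=o_{i+n}$ on the axis.
Let $N_i$ be the unipotent radical of the stabilizer of $\eps_i$ in $\Isom(Z_i)$.
It preserves the horospheres at $\eps_i$ and acts simply transitively on $\bd Z_i\setminus\{\eps_i\}$.

\begin{definition}
A \emph{frame} $p$ consists of a labelled apartment $a=(\xi_i)$, a point $x\in E_a$, and isometries $\iota_i\colon Z_i\to Z_{\xi_i}$ such that
\[\iota_i(\eps_i)=\xi_{i+1},\qquad\iota_i(\eps_{i+n})=\xi_{i-1},\qquad\iota_i(o_i)=\pr_{\xi_i}x,\]
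and such that $\iota_{i+n}$ is $\iota_i$ followed by the perspectivity.
We write $a(p)$, $\xi_i(p)$, $\iota_i(p)$ for these data, and $\alpha_i(p)$ for the root $\xi_i,\dots,\xi_{i+n}$.
\end{definition}

Every pair $(a,x)$ carries a frame, since $\Isom(Z_i)$ is transitive on unit tangent vectors.
Topologize the set $\cP$ of frames by convergence of the vertices $\xi_i$ and the numbers $x(\xi_i)$, and uniform convergence of the boundary maps $\iota_i\colon\bd Z_i\to V$.

The group $\G$ acts on $\cP$, and \emph{every sequence of frames subconverges after translation by $\G$.}
Indeed, represent the points $x$ by points of flats, and translate so that these pointed flats converge.
Then the pairs $(a,x)$ converge.
Compose each $\iota_i$ with the perspectivity to a fixed vertex $\zeta$ opposite the limit of $\xi_i$.
The images of $o_i$ in $Z_\zeta$ lie on converging lines.
Their Busemann coordinates converge, by Lemma \ref{opposite} and the continuity of $m$.
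So these isometries subconverge, and their limits define a frame.

Three kinds of groups act on $\cP$ from the right.
The actions are continuous and commute with $\G$.

\begin{itemize}
\item
Let $M$ be the product, over $i$ modulo $n$, of the pointwise stabilizers of the axes.
It acts by precomposition on the maps $\iota_i$.

\item
Let $A=\R^2$, and let $e_l$ be the unit vector at angle $l\pi/n$, thought of as pointing to $\xi_l$.
Let $\chi_i$ be the linear form with $\chi_i(e_l)=\sin((l-i)\pi/n)$.
An element $t\in A$ replaces $x$ by $x+t$ and $\iota_i$ by $\iota_i\tau_i(t)$, where $\tau_i(t)$ is the transvection by $\chi_i(t)$ along the axis toward $\eps_i$.

\item
An element $u\in N_i$ keeps the root $\alpha_i$, the values of $x$ on it, and the maps $\iota_l$ for $i<l<i+n$.
It replaces $\iota_i$ and $\iota_{i+n}$ by $\iota_iu$ and $\iota_{i+n}u$.
The other half of the new apartment is the meridian through $\iota_i(u\eps_{i+n})$.
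This determines the rest of the new frame.
\end{itemize}

The actions of $M$ and $A$ commute, and $M\times A$ is simply transitive on the frames with a given labelled apartment.
For $u\in N_i$ and $t\in A$, put $u^t=\tau_i(t)^{-1}u\tau_i(t)$.
Then $p\,u\,t=p\,t\,u^t$.
We have $u^t=u$ if $\chi_i(t)=0$, and $u^t\to1$, locally uniformly in $u$, as $\chi_i(t)\to\infty$.

Let $\cG$ be the free product of the $2n$ groups $N_i$.
We call its elements \emph{words}.
All of our use of the dynamics of $A$ comes from one limit.
Fix $p$ and $t$, and choose $\gamma_l\in\G$ so that $\gamma_l\,p\cdot(lt)\to q$ along a sequence of integers $l\to\infty$.
Let $w$ be a word in those $N_i$ with $\chi_i(t)\ge0$.
Let $w_0$ be obtained from $w$ by deleting the letters with $\chi_i(t)>0$.
Then
\begin{equation}\label{limit}
\gamma_l\,p\,w\cdot(lt)\longrightarrow q\,w_0.
\end{equation}

\begin{lemma}\label{contraction}
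Let $t\in A$.
\begin{enumerate}
\item Let $w,w'$ be words as above with $w_0=w_0'$.
If $a(pw)=a(pw')$ as labelled apartments, then $pw=pw'$.
\item A continuous map from $\cP$ to a Hausdorff space that is invariant under $\G$ and $t$ is invariant under every $N_i$ with $\chi_i(t)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), we have $pw=pw'h$ for some $h\in M\times A$.
Since $h$ commutes with $A$, \eqref{limit} gives $qw_0=qw_0h$, so $h=1$.
In (2), the values at $p$ and at $pu$, for $u\in N_i$, both equal the value at $q$.
\end{proof}

\begin{lemma}\label{normal form}
Let $i\le j<i+n$ and $p\in\cP$.
The map $(z_i,\dots,z_j)\mapsto a(p\,z_i\cdots z_j)$ is a bijection from $N_i\times\dots\times N_j$ onto the labelled apartments that agree with $a(p)$ at $\xi_j,\dots,\xi_{i+n}$.
Its inverse is continuous, jointly in $p$ and the apartment.

For every word $w$ in $N_i,\dots,N_j$, there are unique $z_k\in N_k$ with
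\[pw=p\,z_i\cdots z_j.\]
Here $z_i$ is the product of the letters of $w$ from $N_i$, and likewise for $z_j$.
All of this also holds for products in descending order.
\end{lemma}

\begin{proof}
The element $z_i$ chooses the vertex $\xi_{i+n+1}$ freely.
Then $z_{i+1}$ keeps this choice and chooses $\xi_{i+n+2}$, and so on.
The resulting path $\xi_j,\dots,\xi_{j+n+1}$ determines the apartment.
This gives the bijection, and it computes the inverse by continuous steps.
In descending order one extends the path at its other end.

The roots $\alpha_i,\dots,\alpha_j$ all contain $\xi_j,\dots,\xi_{i+n}$, so $a(pw)=a(p\,z_i\cdots z_j)$ for unique $z_k$.
Some $t$ has $\chi_i(t),\dots,\chi_j(t)>0$, so the frames agree by Lemma \ref{contraction}(1).
Finally, only letters from $N_i$ change $\iota_{i+n}$, and only letters from $N_j$ change $\iota_j$.
\end{proof}

In particular, the actions of $N_i$ and $N_{i+1}$ commute.
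We call the $z_k$ the \emph{coordinates} of $w$ at $p$.
The inner coordinates might depend on $p$.
Our goal is to prove that they are constant along $\cG$-orbits.

For $1\ne u\in N_j$, there are unique $u',u''\in N_{j+n}$ such that $u'uu''$ interchanges $\eps_j$ and $\eps_{j+n}$.
They are determined by $u'u\eps_{j+n}=\eps_j$ and $uu''\eps_j=\eps_{j+n}$.
Thus $u\mapsto u''$ is a bijection between the nontrivial elements of $N_j$ and those of $N_{j+n}$.
The word $\mu(u)=u'uu''$ reflects the labels:
\[\xi_l(p\,\mu(u))=\xi_{2j-l}(p).\]

\begin{lemma}\label{weyl}
Let $\cO$ be a $\cG$-orbit, and let $\mu=\mu(u)$ with $1\ne u\in N_j$.
Let $k\not\equiv j\pmod n$, and put $k^*=2j+n-k$.
There is an isomorphism $v\mapsto v^*$ from $N_k$ to $N_{k^*}$ such that $\mu^{-1}v\mu$ acts on $\cO$ as $v^*$.
\end{lemma}

\begin{proof}
For any frame $p$ we have $\xi_{k^*+n}(p\mu)=\xi_k(p)$.
So we can define
\[\kappa(p)=\iota_{k^*+n}(p\mu)^{-1}\,\iota_k(p)\colon Z_k\to Z_{k^*}.\]
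This isometry takes $\eps_k$ to $\eps_{k^*}$ and $\eps_{k+n}$ to $\eps_{k^*+n}$.
Put $v^*(p)=\kappa(p)v\kappa(p)^{-1}$.

The labelled apartments of $p\,v\mu$ and $p\,\mu\,v^*(p)$ agree on the root $\alpha_{k^*}$.
Both have $\iota_k(p)(v\eps_{k+n})$ as the next vertex, so they are equal.
One of $t=\pm e_j$ satisfies $\chi_j(t)=0$ and $\chi_k(t)=\chi_{k^*}(t)>0$.
By Lemma \ref{contraction}(1),
\begin{equation}\label{pointwise weyl}
p\,v\,\mu=p\,\mu\,v^*(p).
\end{equation}

Fix $v$.
It remains to show that the map $\varphi(p)=v^*(p)$ is $\cG$-invariant.
It is continuous and $\G$-invariant.
It is also invariant under $t=\pm e_j$, because $t$ commutes with $\mu$ and $\kappa(p)$ conjugates $\tau_k(t)$ to $\tau_{k^*}(t)$.
By Lemma \ref{contraction}(2), $\varphi$ is invariant under $N_l$ for all $l\not\equiv j\pmod n$.

Now let $l\equiv j\pmod n$, and choose $\nu=\mu(u_1)$ with $1\ne u_1\in N_{l-1}$.
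Apply \eqref{pointwise weyl} with $\nu$ in place of $\mu$.
It shows that for each frame $q$ and each $z\in N_l$, there is $v_1\in N_{l+n-2}$ with $qz=q\,\nu^{-1}v_1\nu$.
Since $n\ge3$, the indices of the letters in this word are not congruent to $j$ modulo $n$.
Therefore $\varphi(qz)=\varphi(q)$.
\end{proof}

Let $u\in N_i$ and $v\in N_{i+n-1}$.
By Lemma \ref{normal form}, we can write
\[p\,u^{-1}vu=p\,v\,y_{i+n-2}\cdots y_{i+1},\qquad y_k=y_k(p;u,v)\in N_k.\]
The functions $y_k$ are continuous and $\G$-invariant, and they satisfy
\begin{equation}\label{scaling}
y_k(pt;u^t,v^t)=y_k(p;u,v)^t.
\end{equation}
The computation in the next proof is modelled on \cite[Chapter 6]{tw}.

\begin{lemma}\label{widest}
On each $\cG$-orbit $\cO$, the elements $y_k(p;u,v)$ do not depend on $p$.
Moreover, for $i<k<i+n-1$ and $y\in N_k$, there are pairs $(u_l,v_l)$ such that, on $\cO$,
\[y_k(u_l,v_l)\to y\qquad\text{and}\qquad y_j(u_l,v_l)\to1\quad(i<j<k).\]
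\end{lemma}

\begin{proof}
We may assume $u,v\ne1$.
Write $\mu(u)=u'uu''$.
Since $u'\in N_{i+n}$ commutes with $v$, Lemma \ref{weyl} gives
\[u^{-1}vu=u''v^*(u'')^{-1}\quad\text{on }\cO,\qquad\text{where }v^*\in N_{i+1}.\]
Define
\[S(u,v)=(\tilde u,\tilde v)=\bigl((v^*)^{-1},(u'')^{-1}\bigr)\in N_{i+1}\times N_{i+n}.\]
The map $S$ depends only on $\cO$, and it is a bijection between pairs of nontrivial elements.
The identity above reads $u^{-1}vu=\tilde v^{-1}(\tilde u^{-1}\tilde v\tilde u)\tilde u^{-1}$.
Expand the parenthesis at the frame $p\tilde v^{-1}$ and compare coordinates.
We obtain
\[y_{i+1}(p;u,v)=\tilde u^{-1},\qquad y_k(p;u,v)=y_k(p\tilde v^{-1};\tilde u,\tilde v)\quad(i+2\le k\le i+n-2).\]
By induction on $k-i$, the element $y_k(p;u,v)^{-1}$ is the first entry of $S^{k-i}(u,v)$.
So it does not depend on $p\in\cO$.
We also see that, at every frame, $y_k$ takes all values in $N_k$ as $(u,v)$ varies.

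For the second assertion, put $t_l=le_k$.
Then $\chi_k(t_l)=0$, while $\chi_j(t_l)\to\infty$ for $i<j<k$.
Fix $p\in\cO$.
Along a subsequence, $\G$-translates of $q_l=p\cdot(-t_l)$ converge to a frame $q$.
Choose $(u,v)$ with $y_k(q;u,v)=y$, and put $(u_l,v_l)=(u^{t_l},v^{t_l})$.
By \eqref{scaling}, $y_j(p;u_l,v_l)=y_j(q_l;u,v)^{t_l}$.
This tends to $y$ for $j=k$, and to $1$ for $j<k$.
\end{proof}

\begin{lemma}\label{constant}
The coordinates of every word in $N_i,\dots,N_{i+n-1}$ are constant on each $\cG$-orbit $\cO$.
\end{lemma}

\begin{proof}
We use ascending order.
We show by induction on $r$ that, for all $i$ and all such words, the first $r$ coordinates are constant on $\cO$.
For $r=1$ this is part of Lemma \ref{normal form}.
Assume it holds for some $r<n$, and take $i=1$ to simplify notation.

For $2\le k\le n$, let $H_k\le\cG$ be generated by the elements $u^{-1}yu$ with $u\in N_1$ and $y\in N_k\cup\dots\cup N_n$.
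Each $H_k$ is normalized by $N_1$, and its elements have $z_1=1$.
Call such an element \emph{good} if its coordinates $z_2,\dots,z_{r+1}$ are constant on $\cO$.

By Lemma \ref{widest}, every element of $H_n$ acts on $\cO$ as a fixed word in $N_2,\dots,N_n$.
So it is good, by the inductive hypothesis for $N_2,\dots,N_{n+1}$.

Suppose that $2\le k<n$ and that all elements of $H_{k+1}$ are good.
For $u\in N_1$ and $v\in N_n$, we have
\[y_k\cdots y_2=(v\,y_{n-1}\cdots y_{k+1})^{-1}\,u^{-1}vu\quad\text{on }\cO,\]
and the right side lies in $H_{k+1}$.
By Lemma \ref{widest}, for any $y\in N_k$ we can make the letters on the left converge to $y,1,\dots,1$.
Given $w\in H_k$, write it as a product of generators, and substitute these approximations for every $y\in N_k$ that occurs.
We obtain words $w_l$ of fixed length, with convergent letters, that act on $\cO$ as elements of $H_{k+1}$.
By continuity, $pw_l\to pw$ for every $p$, so the coordinates converge as well.
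Hence $w$ is good.

It follows that all elements of $H_2$ are good.
Every word in $N_1,\dots,N_n$ has the form $uw$ with $u\in N_1$ and $w\in H_2$.
So its first $r+1$ coordinates are constant.
\end{proof}

\begin{proposition}\label{symmetric case}
If all $Z_\xi$ are symmetric spaces, then $\bd X$ is Moufang, and some symmetric space $\Delta$ satisfies the hypotheses of Proposition \ref{rough}.
\end{proposition}

\begin{proof}
Every root has the form $\alpha_k(p)$ for a frame $p$ and some $k\in\{1,2\}$.
Let $U$ be the group of permutations of $p\,\cG$ generated by $N_1,\dots,N_n$.
By Lemmas \ref{normal form} and \ref{constant}, $U$ acts freely, and $u\mapsto a(pu)$ is a bijection from $U$ onto the apartments containing the chamber $\sigma=[\xi_n(p),\xi_{n+1}(p)]$.
These apartments cover $\bd X$.

Fix $z\in N_k$, and define
\[\psi(\xi_l(pu))=\xi_l(pzu)\qquad(u\in U,\ l\in\Z/2n).\]
We check that this is well defined.
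The label $l$ of a vertex is determined by its distances to the endpoints of $\sigma$.
Two of our apartments share the vertex labelled $l$ exactly when they share the shortest path containing it and $\sigma$.
This path is the intersection of the roots $\alpha_i,\dots,\alpha_j$ for an interval $[i,j]\subseteq[1,n]$ that depends only on $l$.
By Lemma \ref{normal form} and freeness, $\xi_l(pu_1)=\xi_l(pu_2)$ if and only if $u_1^{-1}u_2\in N_i\cdots N_j$.
This condition is unchanged under left multiplication by $z$.
So $\psi$ is well defined, and it is an automorphism of the polygon.

For $u\in N_i$ with $1\le i\le n$, we have
\[\xi_{i-1}(pu)=\iota_i(p)(u\eps_{i+n}),\qquad\xi_{i+n+1}(pu)=\iota_{i+n}(p)(u\eps_{i+n}),\]
and the same formulas hold at $pz$.
Hence $\psi\circ\iota_l(p)=\iota_l(pz)$ on $\bd Z_l$ for every $l$.
For $k<l<k+n$ we have $\iota_l(pz)=\iota_l(p)$, so $\psi$ fixes every neighbor of $\xi_l(p)$.
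Also $\psi$ takes $a(p)$ to $a(pz)$, which is an arbitrary apartment containing $\alpha_k(p)$.
Thus $\bd X$ is Moufang.

The sets $\Lk(\xi)$ are spheres, so Theorem \ref{classification} identifies $\bd X$ with the boundary of an irreducible symmetric space $\Delta$ of rank two.
It also extends the action of $\G$ to $\Delta$.

It remains to verify condition (2) of Proposition \ref{rough}.
Choose finitely many flats $F_j\subset\Delta$ through $o'$ whose boundaries have empty intersection.
If the condition fails, there is a convergent sequence $\gamma_l\to\gamma$ in $\Isom(X)$ such that $\gamma_lo'$ tends to a point $q\in\bd\Delta$.
By Lemma \ref{bounded flats}, the flats $\gamma_lF_j$ subconverge to $\gamma F_j$.
Then $q$ lies in every $\gamma\,\bd F_j$, a contradiction.
\end{proof}

\subsection{The main results}\label{conclusion}

\begin{theorem}[Theorem \ref{A}]\label{main}
Let $X$ be a proper $\CAT(0)$ space with cocompact isometry group, and suppose $\bdT X$ is a thick irreducible spherical building of dimension one.
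Then $\Isom(X)$ acts by isometries on a model space $\Delta$ of rank two, and there is an equivariant rough isometry $X\to\Delta$.
\end{theorem}

\begin{proof}
The building is compact by Lemma \ref{compact}.
By Proposition \ref{rank one}(3), either Proposition \ref{tree case} or Proposition \ref{symmetric case} applies.
Now use Proposition \ref{rough}.
\end{proof}

\begin{corollary}[Corollary \ref{B}]\label{ricks improved}
Let $\G$ act geometrically on a proper $\CAT(0)$ space $X$ with $\dim(\bdT X)=1$.
If $\diam(\bdT X)=\pi$ and the action on $\bd X$ is not minimal, then \textnormal{(a)} or \textnormal{(b)} holds.
\end{corollary}

\begin{proof}
By Ricks's theorem \cite{ricks}, $\bdT X$ is a spherical building or a spherical join.
If it is a nontrivial join, Theorem \ref{cocompact facts}(3) gives (a).
Otherwise it carries a thick irreducible building structure \cite[Section 3.7]{kl}, and Theorem \ref{main} applies.
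An equivariant rough isometry between proper spaces transfers proper discontinuity and cocompactness, so (b) holds.
\end{proof}

\begin{theorem}[Theorem \ref{C}]\label{all ranks}
Let $\G$ act geometrically on an unbounded proper $\CAT(0)$ space $X$.
If $\G$ has no rank one axis, then \textnormal{(a)} or \textnormal{(b)} holds.
\end{theorem}

\begin{proof}
Apply Theorem \ref{cls}.
A join gives (a), and a building of dimension one gives (b), as in the previous proof.
For a building of higher dimension, Theorem \ref{cls} provides a model space satisfying condition (1) of Proposition \ref{rough}.
Condition (2) holds because the sets in question are finite.
This gives (b).
\end{proof}

\end{document}
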